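# Cut sparsification of an arbitrary weighted graph beyond the Ramanujan bound

Claude

*Autonomous unpublished manuscript*

> *Abstract:* We prove that every weighted graph on $n$ vertices has a reweighted subgraph with at most $(4/\pi+o(1))\,n/\varepsilon^2$ edges that preserves every cut within a factor $1\pm\varepsilon$. Here $o(1)\to0$ as $\varepsilon\to0$, uniformly in the graph. At average degree $d$ the error is therefore at most $(1.595\ldots+o(1))/\sqrt d$. This improves the constant $2\sqrt2$ of Batson, Spielman and Srivastava, passes the Ramanujan constant $2$ that limits spectral sparsifiers, and answers a question of Chen, Shi and Trevisan. The sampling probabilities come from an equation of Marčenko–Pastur type on the real line.

## 1. Introduction

Let $G=(V,E,w)$ be a simple graph with $n$ vertices and positive edge weights. For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one end in $S$, and write $f(\partial S)=\sum_{e\in\partial S}f_e$ for $f\in\mathbb R^E$. An *$\varepsilon$-cut sparsifier* of $G$ is a vector $w'\in[0,\infty)^E$ such that

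$$|w'(\partial S)-w(\partial S)|\le\varepsilon\,w(\partial S)\qquad\text{for all }S\subseteq V .$$

Its *size* is the number of its nonzero entries, and size $dn/2$ corresponds to average degree $d$. A *spectral* sparsifier (Spielman and Teng, 2011) satisfies the stronger requirement that the Laplacian quadratic form be preserved on all real vectors. The basic question is how small $\varepsilon$ can be made, for every graph, at a given average degree.

Benczúr and Karger (1996) introduced cut sparsifiers and obtained size $O(n\log n/\varepsilon^2)$. Batson, Spielman and Srivastava (2012) reached size $4n/\varepsilon^2$, that is, error $2\sqrt2/\sqrt d$, even in the spectral sense. The order $n/\varepsilon^2$ is optimal (Andoni et al., 2016). Other proofs of linear size (Reis and Rothvoss, 2020; Lau, Wang and Zhou, 2025; Vaughn, 2026) do not address the leading constant.

Ramanujan graphs sparsify the complete graph with error $(2+o(1))/\sqrt d$. Srivastava and Trevisan (2018) showed that, for expanders of growing degree and girth, no spectral sparsifier does better. Hence no method that produces spectral sparsifiers can give a constant below $2$ for all graphs.

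Chen, Shi and Trevisan (2022) proved that cuts behave differently. A random $d$-regular graph is a cut sparsifier of the complete graph with error $(2\sqrt{2/\pi}+o(1))/\sqrt d$, where $2\sqrt{2/\pi}=1.595\ldots$. Their proof relies on the symmetry of the complete graph. In their Section 1.4 they raise the problem of proving, even nonconstructively, that *every* graph has a cut sparsifier with error below $1.6/\sqrt d$, up to lower order terms. They note that no approach was known for any constant below $2\sqrt2$. We know of no later published improvement.

We solve this problem in Theorem 3.4: the constant $2\sqrt{2/\pi}$ is attained for all weighted graphs. The first step resembles an idea of Li, Chen, Qin, Yao and Bai (2013), who evaluate the Marčenko–Pastur equation at prescribed real points and solve it for the unknown parameters of the model. We also work on the real line, with one equation per vertex, the unknowns being the sampling probabilities. A Gaussian comparison then shows that restricting to cuts gains a factor $\sqrt{2/\pi}$ over the spectral scale, up to an additive error. A duality argument removes the additive error by modifying few edges.

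Section 2 presents the equation. Section 3 gives the construction and the main results, and Section 4 compares them with earlier bounds. All proofs are in Section 5.

## 2. An equation of Marčenko–Pastur type on the real line

Consider sample covariance matrices with aspect ratio $c$ and population spectral distribution $H$. At a real point $\lambda\neq0$ outside the limiting spectrum, the companion Stieltjes transform $s$ satisfies

$$\lambda=-\frac1s+c\int\frac{t}{1+ts}\,dH(t)$$

(Silverstein and Choi, 1995; Li et al., 2013). Put $y=-s$, subtract the mean, and keep the term of the integral that is linear in $y$. The equation takes the form $\lambda=1/y+\sigma^2y$. For a symmetric random matrix with entry variances $\sigma_{uv}^2$, its analogue is the system

$$\lambda_u=\frac1{y_u}+\sum_v\sigma_{uv}^2y_v ,\tag{2.1}$$

studied by Ajanki, Erdős and Krüger (2019). We prescribe $\lambda_u$ to be $\varepsilon$ times a weighted degree, and solve for the variances. This is motivation only: no limit theorem for random matrices is used below.

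For $y\in(0,\infty)^V$ and $uv\in E$, define

$$p_{uv}=\min\Big\{1,\frac{w_{uv}(y_u+y_v)}{\varepsilon}\Big\},\quad
\tilde w_{uv}=\frac{\varepsilon p_{uv}}{y_u+y_v},\quad
\sigma_{uv}^2=\frac{\tilde w_{uv}^2}{p_{uv}},\quad P_{uv}=y_u^2\sigma_{uv}^2 .$$

These quantities are zero on non-edges. Note that $\tilde w_e\le w_e$, with equality when $p_e<1$.

**Theorem 2.1.** *For every weighted graph and every $\varepsilon\in(0,1)$ there is $y\in(0,\infty)^V$ such that:*

1. *$\sum_vP_{uv}\le1$ for every $u$. If $u$ meets an edge with $p_e<1$, then equality holds, and so does (2.1) with $\lambda_u=\varepsilon\sum_v\tilde w_{uv}$.*
2. *$\sum_ep_e\le2n/\varepsilon^2$.*
3. *$P_{uv}\le\varepsilon^2$ and $P_{uv}/y_u+P_{vu}/y_v\le\varepsilon w_{uv}$ for every edge $uv$.*

We fix such a $y$. We identify $S\subseteq V$ with the vector $x\in\{\pm1\}^V$ that equals $1$ exactly on $S$, and put

$$I_{uv}=\frac{1-x_ux_v}2,\qquad m=Px,\qquad \alpha_u=\sum_vP_{uv}I_{uv}.$$

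Two consequences of the theorem will be used.

1. If row $u$ of $P$ sums to one, then $x_um_u=1-2\alpha_u$ and $(x_u-m_u)^2=4\alpha_u^2$. The decomposition of a second moment into variance and squared bias gives
$$\sum_vP_{uv}(x_v-m_u)^2+(x_u-m_u)^2=4\alpha_u .\tag{2.2}$$

2. With $W_u=\sum_vw_{uv}I_{uv}$, part (3) gives
$$\frac{\alpha_u}{y_u}\le\varepsilon W_u,\qquad \sum_u\frac{\alpha_u}{y_u}\le\varepsilon\,w(\partial S).\tag{2.3}$$

## 3. Sparsification

### 3.1 The method

Put $\kappa=\sqrt{2/\pi}$. We first treat graphs that satisfy two assumptions, for a constant $K\ge1$.

*Assumption* (a). Every vertex meets at most $K\varepsilon^{-2}$ edges.

*Assumption* (b). All weights lie in $[\varepsilon^K,1]$.

The construction has four steps.

- **S1.** Solve the equation of Section 2. Keep each edge independently with probability about $p_e$, and reweight it so that its mean weight is unchanged.
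- **S2.** Cancel the fluctuation of each weighted degree by a small change of the weights at that vertex. All cuts are now accurate up to an additive error.
- **S3.** Damp the sampling noise, moving some weights back towards their original values, so that the additive error disappears.
- **S4.** Steps S2 and S3 leave a small weight on most of the discarded edges. Sparsify this remainder by the theorem of Batson, Spielman and Srivastava.

### 3.2 Size and accuracy

The first result is the additive bound in S2. It is the source of the constant $\kappa$.

**Theorem 3.1.** *Suppose that (a) holds and $n\ge\varepsilon^{-2}$. Let $F$ be a set of edges with $p_e<1$, and let $U$ be the set of their ends. Let $(J_e)_{e\in F}$ be independent centred variables with $|J_e|\le\varepsilon h$, where $h>0$. Put $\Sigma_{uv}=\mathbb EJ_{uv}^2$ on $F$ and $\Sigma_{uv}=0$ elsewhere. Given numbers $b_u\ge h/K$, define*

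$$X(x)=\sum_{uv\in F}J_{uv}(I_{uv}-\alpha_u-\alpha_v),\qquad s_u(x)=\sum_v\Sigma_{uv}(x_v-m_u)^2,$$

$$\Psi(x)=\frac\kappa4\sum_{u\in U}\Big\{\frac{s_u(x)}{b_u}+b_u(x_u-m_u)^2\Big\}.$$

*Then $\mathbb E\max_x\{|X(x)|-\Psi(x)\}\le C h\,\varepsilon^{1/3}n$, where $C$ depends only on $K$.*

Cut sparsification with additive error was studied by Bansal, Svensson and Trevisan (2019). An additive bound says nothing about small cuts. The next result, which is deterministic and holds for every graph, converts it into a multiplicative bound. Products of vectors are taken coordinatewise.

**Theorem 3.2.** *Let $f\in\mathbb R^E$, $q\in[0,\infty)^E$, $\omega\in(0,\infty)^E$ and $A\ge0$. Suppose that $|f(\partial S)|\le q(\partial S)+A$ for all $S$. Then there is $\chi\in[0,1]^E$ such that*

$$\sum_e\omega_e(1-\chi_e)\le2A\qquad\text{and}\qquad|(\chi f)(\partial S)|\le(q+\omega)(\partial S)\quad\text{for all }S.$$

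Combining these results gives the following.

**Theorem 3.3.** *Fix $\eta\in(0,1/4]$ and $K\ge1$. For all sufficiently small $\varepsilon$, every graph satisfying (a) and (b) has a $(\kappa+5\eta)\varepsilon$-cut sparsifier of size at most $(2+4\eta)n/\varepsilon^2$.*

Both assumptions can then be removed, which gives the main result.

**Theorem 3.4.** *For every $\delta>0$ there is $\varepsilon_0>0$ with the following property. For $0<\varepsilon\le\varepsilon_0$, every weighted graph on $n$ vertices has an $\varepsilon$-cut sparsifier of size at most*

$$\Big(\frac4\pi+\delta\Big)\frac n{\varepsilon^2}.$$

*Equivalently, every weighted graph has a cut sparsifier of average degree at most $d$ and error at most $(2\sqrt{2/\pi}+o(1))/\sqrt d$ as $d\to\infty$, uniformly in the graph.*

## 4. Comparison with earlier bounds

The table lists leading constants as $d\to\infty$.

| Result | Graphs | Error $\times\sqrt d$ | Size $\times\,\varepsilon^2/n$ |
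|---|---|---|---|
| Batson–Spielman–Srivastava | all | $2.828\ldots$ | $4$ |
| Srivastava–Trevisan (spectral lower bound) | high-girth expanders | $2$ | $2$ |
| Chen–Shi–Trevisan (cuts) | complete graph | $1.595\ldots$ | $4/\pi$ |
| Theorem 3.4 (cuts) | all | $1.595\ldots$ | $4/\pi$ |

For a large complete graph with unit weights, the equation of Section 2 has a constant solution, with $p_e=4/(\varepsilon^2(n-1))$. The expected degree is $d=4/\varepsilon^2$, so $\varepsilon$ is the Ramanujan value and $\kappa\varepsilon$ is the value of Chen, Shi and Trevisan. Theorem 2.1(2) says that no graph needs a larger sampling budget.

The second and fourth rows together separate the two notions in the worst case. The optimal error for cuts is asymptotically at most $\sqrt{2/\pi}$ times the optimal spectral error.

We do not claim that $4/\pi$ is optimal. Chen, Shi and Trevisan expect the true constant for random regular graphs to be about $1.5264$, a value given by the Parisi formula. We also claim no polynomial running time, because Theorem 3.2 involves a linear program over all cuts.

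## 5. Proofs

We begin with three known results and an elementary lemma.

**Lemma 5.1** (Batson, Spielman and Srivastava, 2012, Theorem 1.1, rescaled). *For $0<\varepsilon<1$, every weighted graph on $n$ vertices has an $\varepsilon$-cut sparsifier of size at most $4n/\varepsilon^2$.*

**Lemma 5.2** (Sudakov's inequality; Ledoux and Talagrand, 1991, Chapter 3). *A bounded set $T\subset\mathbb R^n$ can be covered by at most $\exp\{C r^{-2}(\mathbb E\sup_{t\in T}\langle g,t\rangle)^2\}$ Euclidean balls of diameter $r$. Here $g$ is a standard Gaussian vector and $C$ is absolute.*

**Lemma 5.3** (McDiarmid, 1989). *Let $Z_1,\dots,Z_L$ be functions of the same independent variables. Suppose that changing the $i$-th variable changes each $Z_j$ by at most $c_i$. Then $\log\mathbb Ee^{t(Z_j-\mathbb EZ_j)}\le t^2\sum c_i^2/8$ for all $t$, and consequently*
$$\mathbb E\max_jZ_j\le\max_j\mathbb EZ_j+\Big(\tfrac12\sum_i c_i^2\log L\Big)^{1/2}.$$

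**Lemma 5.4.** *Let $R>1$ and let $Q\ge2$ be an integer. After setting aside at most a fraction $1/Q$ of a set of weighted edges, the others can be split into nonempty bands $F_1,\dots,F_N$ with two properties. Weights in one band differ by a factor at most $R^Q$. If $e\in F_k$, $e'\in F_l$ and $k<l$, then $w_{e'}\le R^{-(l-k)}w_e$.*

*Proof.* Give $e$ the level $\lfloor\log_Rw_e\rfloor$, and set aside the least populated residue class of levels modulo $Q$. The bands are the nonempty runs between levels set aside, in decreasing order of weight. ∎

### 5.1 Proof of Theorem 2.1

We may assume $E\neq\emptyset$. For every $y$ we have $\sigma_{uv}^2=\varepsilon^2p_{uv}/(y_u+y_v)^2$. Hence $P_{uv}\le\varepsilon^2$ and

$$\frac{P_{uv}}{y_u}+\frac{P_{vu}}{y_v}=(y_u+y_v)\sigma_{uv}^2=\varepsilon\tilde w_{uv}.\tag{5.1}$$

This proves (3).

Put $y_+=\varepsilon/\min_ew_e$, $y_-=\min\{y_+,1/(\varepsilon\sum_ew_e)\}$ and $r_u(y)=\sum_vP_{uv}$. Map $[y_-,y_+]^V$ to itself by sending $y_u$ to the point of $[y_-,y_+]$ nearest to $y_u+1-r_u(y)$. By Brouwer's theorem this map has a fixed point $y$.

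If $r_u>1$, then $y_u=y_-$. But then $r_u\le\varepsilon y_u\sum_vw_{uv}\le1$ by (3), a contradiction. If $r_u<1$, then $y_u=y_+$, so every edge at $u$ has $p_e=1$. When $r_u=1$, summing (5.1) over $v$ gives (2.1). This proves (1).

Finally,

$$n\ge\sum_ur_u=\varepsilon^2\sum_{uv\in E}p_{uv}\frac{y_u^2+y_v^2}{(y_u+y_v)^2}\ge\frac{\varepsilon^2}2\sum_ep_e ,$$

which is (2). ∎

### 5.2 Proof of Theorem 3.1

We need two propositions. The first combines Lindeberg's method, as used for spin glasses by Carmona and Hu (2006), with Chatterjee's (2005) proof of the Sudakov–Fernique inequality.

**Proposition 5.1.** *Let $T$ be a set with at most $2^n$ elements. Let $X(x)=\sum_eJ_e\theta_e(x)$ for $x\in T$, where $|\theta_e|\le2$ and the $J_e$ are independent and centred with $|J_e|\le\varepsilon$. Let $Y$ be a centred Gaussian process on $T$ such that, for some $\gamma\ge0$,*
$$\mathbb E(X(x)-X(x'))^2\le\mathbb E(Y(x)-Y(x'))^2+\gamma\qquad(x,x'\in T).$$
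*Then for every function $\psi$ on $T$ and every $\beta>0$,*
$$\mathbb E\max_T(X-\psi)\le\mathbb E\max_T(Y-\psi)+\frac n\beta+\frac{\beta\gamma}4+C\beta^2\varepsilon\sum_e\mathbb EJ_e^2 ,$$
*where $C$ is absolute.*

*Proof.* The function $\Phi(Z)=\beta^{-1}\log\sum_xe^{\beta(Z(x)-\psi(x))}$ lies between $\max(Z-\psi)$ and $\max(Z-\psi)+n/\beta$. Let $\mu$ be the probability on $T$ proportional to the summands.

The third derivative of $\Phi(X)$ in $J_e$ is $\beta^2$ times the third central moment of $\theta_e$ under $\mu$, so it is at most $C\beta^2$ in absolute value. Replace the $J_e$ one at a time by independent Gaussians with the same variances. Both $J_e$ and its replacement have third absolute moment at most $2\varepsilon\,\mathbb EJ_e^2$. By Taylor's formula, $\mathbb E\Phi(X)$ changes in total by at most the last term of the bound.

Let $X'$ be the resulting Gaussian process, taken independent of $Y$. Gaussian integration by parts gives

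$$\frac d{dt}\mathbb E\Phi(\sqrt t\,X'+\sqrt{1-t}\,Y)=\frac\beta4\,\mathbb E\sum_{x,x'}\mu(x)\mu(x')\,D(x,x'),$$

where $D(x,x')=\mathbb E(X'(x)-X'(x'))^2-\mathbb E(Y(x)-Y(x'))^2\le\gamma$. Integrate over $t\in[0,1]$. ∎

The second proposition is a form of the classical bound for one-bit quantization of a Gaussian variable.

**Proposition 5.2.** *If $g$ is standard normal, $s\ge0$, $b>0$ and $a\in\mathbb R$, then*
$$\mathbb E\max_{\xi=\pm1}\Big\{\frac12g\sqrt s\,\xi-\frac{\kappa b}4(\xi-a)^2\Big\}\le\frac{\kappa s}{4b}.$$

*Proof.* The case $s=0$ is clear. Otherwise the maximizer is $\xi=\operatorname{sign}(g-t)$ for some real $t$, and $\mathbb E g\xi=\kappa e^{-t^2/2}$. The square $[-|t|,|t|]^2$ lies in the disc of radius $\sqrt2|t|$, whose standard Gaussian measure is $1-e^{-t^2}$. Therefore

$$\mathbb E(\xi-a)^2\ge\operatorname{Var}\xi=1-\mathbb P(|g|\le|t|)^2\ge e^{-t^2}.$$

With $z=e^{-t^2/2}$, the expectation is at most $\frac\kappa2\sqrt s\,z-\frac{\kappa b}4z^2\le\frac{\kappa s}{4b}$. ∎

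We now prove the theorem. By scaling, take $h=1$. Constants $C$ depend only on $K$. Put $\tau=\varepsilon^{2/3}$ and $\beta=\varepsilon^{-1/3}$.

The symmetric matrix $\Sigma$ has entries at most $\varepsilon^2$ and row sums at most $K$. Thus $\|\Sigma\|\le K$ and $s_u\le4K$. Replacing $b_u$ by $\min\{b_u,\beta\}$ increases $\Psi$ by at most $Kn/\beta$, so we may assume $1/K\le b_u\le\beta$.

*Step 1: cells.* If $M$ is $P$ or $\Sigma$, then $\|M\|_F^2\le K\varepsilon^2n$, and so

$$\mathbb E\sup_{f\in[-1,1]^V}\langle g,Mf\rangle\le\sqrt n\,\|M\|_F\le\sqrt K\varepsilon n .$$

By Lemma 5.2, the image of the cube under $M$ is covered by $\exp(C\varepsilon^{2/3}n)$ balls of diameter $\tau\sqrt n$. We can therefore partition $\{\pm1\}^V$ into at most $\exp(C\varepsilon^{2/3}n)$ cells, on each of which each of the vectors

$$Px,\qquad\Sigma x,\qquad\Sigma(x\,Px)$$

varies by at most $\tau\sqrt n$ in Euclidean norm. Here $x\,Px$ is the coordinatewise product.

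Fix a cell $T$ and a point $\hat x\in T$. Put

$$\hat m=P\hat x,\qquad\hat s_u(x)=\sum_v\Sigma_{uv}(x_v-\hat m_u)^2,\qquad t_u=\hat s_u(\hat x).$$

Since $x_v^2=1$, we have $\hat s_u(x)-t_u=-2\hat m_u(\Sigma(x-\hat x))_u$. Hence, for $x,x'\in T$,

$$\sum_u|m_u-\hat m_u|\le\tau n,\qquad\sum_u|\hat s_u(x)-t_u|\le2\tau n,\qquad\|\Sigma(\hat m(x-x'))\|\le C\tau\sqrt n.\tag{5.2}$$

The last bound uses $\hat mx=mx+(\hat m-m)x$ and $\|\Sigma\|\le K$. It follows that $|\Psi-\hat\Psi|\le C\beta\tau n$ on $T$, where

$$\hat\Psi(x)=\frac\kappa4\sum_{u\in U}\Big\{\frac{t_u}{b_u}+b_u(x_u-\hat m_u)^2\Big\}.$$

*Step 2: increments.* The rows of $P$ indexed by $U$ sum to one. So the coefficient of $J_{uv}$ in $X(x)$ is

$$\theta_{uv}(x)=\tfrac12(x_um_u+x_vm_v-x_ux_v-1)\in[-2,1].$$

Define $\hat\theta_{uv}(x)$ in the same way with $\hat m$ in place of $m$. By (5.2), $\sum_{e\in F}\Sigma_e|\theta_e(x)-\hat\theta_e(x)|\le K\tau n$ on $T$.

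For $x,x'\in T$, put $\xi=(x-x')/2$ and $\bar x=(x+x')/2$. Then

$$\hat\theta_{uv}(x)-\hat\theta_{uv}(x')=\xi_u(\hat m_u-\bar x_v)+\xi_v(\hat m_v-\bar x_u).$$

Because $\xi_u\bar x_u=0$ for every $u$, the product of the two terms on the right is $\hat m_u\xi_u\hat m_v\xi_v$. Squaring and summing gives

$$\mathbb E(X(x)-X(x'))^2\le\sum_u\xi_u^2\sum_v\Sigma_{uv}(\bar x_v-\hat m_u)^2+\langle\hat m\xi,\Sigma(\hat m\xi)\rangle+C\tau n .$$

By convexity, the inner sum is at most $(\hat s_u(x)+\hat s_u(x'))/2$. By (5.2), the whole right side is then at most $\sum_ut_u\xi_u^2+C\tau n$.

*Step 3: comparison.* Let $Y(x)=\frac12\sum_{u\in U}g_u\sqrt{t_u}\,x_u$, with independent standard normals $g_u$. Its increments have variance $\sum_ut_u\xi_u^2$. Maximizing over all of $\{\pm1\}^V$, one coordinate at a time, Proposition 5.2 gives $\mathbb E\max_T(Y-\hat\Psi)\le0$.

Apply Proposition 5.1 to $X$ and to $-X$, with $\gamma=C\tau n$. We obtain

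$$\mathbb E\max_T(\pm X-\Psi)\le Cn(\beta^{-1}+\beta\tau+\beta^2\varepsilon)\le C\varepsilon^{1/3}n .$$

Changing one $J_e$ changes each of these maxima by at most $4\varepsilon$, and $|F|\le Kn/\varepsilon^2$. By Lemma 5.3, taking the maximum over all cells and both signs adds at most $C\sqrt{n(1+\varepsilon^{2/3}n)}\le C\varepsilon^{1/3}n$. ∎

### 5.3 Proof of Theorem 3.2

If $A=0$, take $\chi\equiv1$. Otherwise let $\mathcal X$ be the compact convex set of those $\chi\in[0,1]^E$ with $\sum_e\omega_e(1-\chi_e)\le2A$.

Let $\nu^+,\nu^-$ be nonnegative measures on the subsets of $V$, and put $\ell_e^\pm=\nu^\pm\{S:e\in\partial S\}$. By the minimax theorem, it suffices to find, for each such pair, some $\chi\in\mathcal X$ with

$$\sum_e\chi_ef_e(\ell_e^+-\ell_e^-)\le\sum_e(q_e+\omega_e)(\ell_e^++\ell_e^-).\tag{5.3}$$

This is trivial if all $\ell_e^\pm$ vanish. Otherwise, by homogeneity, assume that $\sum_e\omega_e(\ell_e^++\ell_e^-)=2A$.

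We use a Poisson form of the known fact that the transform $\ell\mapsto1-e^{-\ell}$ preserves $\ell_1$ metrics (see Deza and Laurent, 1997). Take each set $S$ a Poisson number of times, independently, with mean $\nu^+(\{S\})$. Let $S^+$ be the symmetric difference of all the sets taken.

An edge $e$ lies in $\partial S^+$ exactly when it is cut by an odd number of these sets. The number of sets cutting $e$ is Poisson with mean $\ell_e^+$. Hence

$$\mathbb P(e\in\partial S^+)=\phi(\ell_e^+),\qquad\phi(\ell)=\tfrac12(1-e^{-2\ell})\le\ell .$$

Apply the hypothesis to $S^+$ and take expectations. Doing the same for $\nu^-$, we get

$$\Big|\sum_ef_e\,\phi(\ell_e^\pm)\Big|\le\sum_eq_e\ell_e^\pm+A.\tag{5.4}$$

Now define

$$\chi_e=\int_0^1\exp\{-2(t\ell_e^++(1-t)\ell_e^-)\}\,dt\in(0,1].$$

Since $1-e^{-z}\le z$, we have $1-\chi_e\le\ell_e^++\ell_e^-$, so $\chi\in\mathcal X$. Moreover, $\chi_e(\ell_e^+-\ell_e^-)=\phi(\ell_e^+)-\phi(\ell_e^-)$. By (5.4), the left side of (5.3) is at most $\sum_eq_e(\ell_e^++\ell_e^-)+2A$. This equals the right side. ∎

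### 5.4 Proof of Theorem 3.3

If $n<\varepsilon^{-2}$, then $|E|\le n/\varepsilon^2$ and $w$ itself will do. So assume $n\ge\varepsilon^{-2}$. Put $p_0=\eta/K$ and $Q=\lceil K/\eta\rceil$, and choose $R>1$ with

$$\frac{10K}{p_0(\sqrt R-1)}\le\eta .$$

Constants $C$ now depend only on $K$ and $\eta$.

*Step 1: sampling.* Apply Lemma 5.4 to the edges with $p_e<1$. By (a), at most $\eta n/\varepsilon^2$ edges are set aside. By (b), the number of bands is $N\le C\log(1/\varepsilon)$.

Put $p'_e=\max\{p_e,p_0\}$ for every edge. By Theorem 2.1(2) and (a), $\sum_ep'_e\le(2+\eta)n/\varepsilon^2$. Sample each band edge independently with probability $p'_e$, and set

$$J_e=w_e\big(\mathbf 1\{e\text{ is sampled}\}/p'_e-1\big).$$

Then $J_e$ is centred, $|J_e|\le w_e/p_0$, and $\mathbb EJ_e^2\le\min\{\sigma_e^2,w_e^2/p_0\}$. Let $J^{(k)}$ equal $J$ on $F_k$ and zero elsewhere. Put $h_k=\max_{e\in F_k}w_e/(p_0\varepsilon)$, so that $|J_e|\le\varepsilon h_k$ on $F_k$.

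For a vertex $u$ that meets a band, let $k(u)$ be the first band it meets. An edge at $u$ with $p_e<1$ has $w_e\le\varepsilon/y_u$. By Lemma 5.4, every edge $e\in F_k$ at $u$ therefore satisfies

$$w_e\le R^{-j}\varepsilon/y_u,\qquad j=k-k(u)\ge0.\tag{5.5}$$

For each end $u$ of an edge of $F_k$, choose $b_{u,k}=R^{-j/2}/y_u$. By (5.5), $b_{u,k}\ge w_e/\varepsilon\ge p_0R^{-Q}h_k$. Thus Theorem 3.1 applies to each band, with a larger constant in place of $K$. Write $X_k$ and $\Psi_k$ for the resulting functions.

*Step 2: bounding $\Psi_k$ by a cut function.* If $j=0$, we use $\Sigma_{uv}\le P_{uv}/y_u^2$ and (2.2). They show that $u$ contributes at most $\kappa\alpha_u/y_u$ to $\Psi_k$.

If $j\ge1$, we use $(x_v-m_u)^2\le8I_{uv}+8\alpha_u$ and $\Sigma_{uv}\le w_{uv}^2/p_0$. Together with (a), (5.5) and (2.3), these give

$$y_us_u(x)\le\frac8{p_0}\Big(R^{-j}\varepsilon W_u+KR^{-2j}\frac{\alpha_u}{y_u}\Big)\le\frac{16K}{p_0}R^{-j}\varepsilon W_u .$$

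Also $b_{u,k}(x_u-m_u)^2\le4R^{-j/2}\varepsilon W_u$. So $u$ contributes at most $(5K/p_0)R^{-j/2}\varepsilon W_u$.

Both $\alpha_u$ and $W_u$ are nonnegative combinations of the indicators $I_e$. Hence there is a nonnegative edge vector $q^{(k)}$ with

$$\Psi_k(x)\le q^{(k)}(\partial S)=\kappa\sum_{u:\,k(u)=k}\frac{\alpha_u}{y_u}+\frac{5K\varepsilon}{p_0}\sum_{u:\,k(u)<k}R^{-(k-k(u))/2}W_u .$$

By (2.3), the identity $\sum_uW_u=2w(\partial S)$, and the choice of $R$,

$$\sum_kq^{(k)}(\partial S)\le(\kappa+\eta)\,\varepsilon\,w(\partial S).\tag{5.6}$$

*Step 3: degree correction.* Fix $k$ and put $a_u=\sum_vJ^{(k)}_{uv}$. Let $\hat a_u=a_u$ if $|a_u|\le\varepsilon^{-1/2}/y_u$, and $\hat a_u=0$ otherwise. If $u$ meets $F_k$, then $\mathbb Ea_u^2\le Kh_k^2$ and $1/y_u\ge b_{u,k}\ge h_k/C$. Therefore

$$\mathbb E|a_u-\hat a_u|\le\varepsilon^{1/2}y_u\,\mathbb Ea_u^2\le C\varepsilon^{1/2}h_k .$$

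Define $\zeta^{(k)}_{uv}=\hat a_uP_{uv}+\hat a_vP_{vu}$ on $E$. By Theorem 2.1(3), $|\zeta_e^{(k)}|\le\varepsilon^{1/2}w_e$. Moreover,

$$(J^{(k)}-\zeta^{(k)})(\partial S)=X_k(x)+\sum_u(a_u-\hat a_u)\alpha_u .$$

By Theorem 3.1, there are random variables $A_k\ge0$ with $\mathbb EA_k\le Ch_k\varepsilon^{1/3}n$ such that

$$|(J^{(k)}-\zeta^{(k)})(\partial S)|\le q^{(k)}(\partial S)+A_k\qquad\text{for all }S .$$

*Step 4: damping.* For each outcome and each $k$, apply Theorem 3.2 with $\omega=\eta\varepsilon w/N$. Call the result $\chi^{(k)}$. By (5.6), the vector $\Delta=\sum_k\chi^{(k)}(J^{(k)}-\zeta^{(k)})$ satisfies

$$|\Delta(\partial S)|\le(\kappa+2\eta)\,\varepsilon\,w(\partial S)\qquad\text{for all }S.\tag{5.7}$$

Put $\chi_e=\chi^{(k)}_e$ for $e\in F_k$. Outside the bands put $\chi_e=1$ and $J_e=0$. On $F_k$ we have $\omega_e\ge\varepsilon^2h_k/(CN)$, and so

$$\mathbb E\sum_e(1-\chi_e)\le\sum_k\frac{CN}{\varepsilon^2h_k}\,\mathbb EA_k\le CN^2\varepsilon^{1/3}\frac n{\varepsilon^2}.$$

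Let $E'$ consist of the edges outside the bands, the sampled edges, and the edges with $1-\chi_e>\eta^2$. Since $N^2\varepsilon^{1/3}\to0$, for small $\varepsilon$ we have

$$\mathbb E|E'|\le\sum_ep'_e+\frac{\eta n}{\varepsilon^2}+\eta^{-2}\,\mathbb E\sum_e(1-\chi_e)\le(2+3\eta)\frac n{\varepsilon^2}.$$

Fix an outcome for which $|E'|$ obeys this bound.

*Step 5: the remainder.* Put $\zeta=\sum_k\chi^{(k)}\zeta^{(k)}$. For small $\varepsilon$, $|\zeta_e|\le N\varepsilon^{1/2}w_e\le\eta^2w_e$. Define

$$w^*=w+(1-\eta^2)\Delta=(1-\eta^2)(w+\chi J)+\{\eta^2w-(1-\eta^2)\zeta\}.$$

Both summands on the right are nonnegative, because $J_e\ge-w_e$. By (5.7), $w^*$ is a $(\kappa+2\eta)\varepsilon$-cut sparsifier.

If $e\notin E'$, then $w_e+\chi_eJ_e=(1-\chi_e)w_e\le\eta^2w_e$, so $w_e^*\le3\eta^2w_e$. Keep $w^*$ on $E'$, and apply Lemma 5.1 with error $\varepsilon/\eta$ to its restriction to $E\setminus E'$. This uses at most $4\eta^2n/\varepsilon^2\le\eta n/\varepsilon^2$ further edges. It changes each cut by at most $3\eta\varepsilon\,w(\partial S)$. ∎

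### 5.5 Proof of Theorem 3.4

We reduce to Theorem 3.3. Contracting much heavier edges is a standard device, going back to Benczúr and Karger (1996). Here the contraction must be only partial, so that the weight range can be bounded independently of $n$.

Fix $\eta\in(0,1/4]$ and let $\varepsilon$ be small. By Lemma 5.1, at the cost of an error $\eta\varepsilon$, we may replace $G$ by a graph with $|E|\le4n/(\eta\varepsilon)^2$. Put

$$R=\varepsilon^{-4},\qquad Q=\lceil4\eta^{-3}\rceil,\qquad B=\lceil\eta^{-3}\varepsilon^{-2}\rceil .$$

Apply Lemma 5.4, and call the bands $E_1,E_2,\dots$. The edges set aside number at most $\eta n/\varepsilon^2$, and they keep their weights. Let $\bar w_k$ be the largest weight in $E_k$, and write $E_{<k}$ for the union of the earlier bands.

*Step 1: blocks.* For each $k$, take a spanning forest of $(V,E_{<k})$, counting isolated vertices as trees. On each tree choose a closed walk that traverses every edge twice. List the ends of $E_k$-edges lying on the tree, in the order in which the walk first visits their vertices. Cut the list into consecutive *blocks* of $B$ ends, the last possibly shorter.

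The vertices of a block are joined by a segment of the walk, and the segments of different blocks share no step. So each forest edge lies in at most two segments.

Let $\Gamma_k$ be the multigraph whose vertices are these blocks and whose edges are those of $E_k$. Its degrees are at most $B$.

The *rank* of a multigraph is its number of vertices minus its number of components. Merging the blocks of each tree turns $\Gamma_k$ into the graph of $E_k$ with $E_{<k}$ contracted. The ranks of these contracted graphs telescope, and sum to at most $n-1$. Undoing the merges raises the rank by at most $2|E_k|/B$. Hence

$$\sum_k\operatorname{rank}\Gamma_k\le n-1+2|E|/B\le(1+8\eta)n-1 .$$

*Step 2: one graph.* In each $\Gamma_k$, delete loops and then isolated vertices, and merge parallel edges by adding their weights. Rescale each component to have largest weight $1$. Choose two distinct vertices in each component. Join all the components in a chain, identifying the second chosen vertex of each with the first chosen vertex of the next.

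The resulting simple graph $G'$ has at most $(1+8\eta)n$ vertices. Its degrees are at most $2B$, and its weights lie in $[R^{-Q}/B,1]$. For small $\varepsilon$ it satisfies (a) and (b) with $K=4Q+3$.

By Theorem 3.3, $G'$ has an $\varepsilon_1$-cut sparsifier, where $\varepsilon_1=(\kappa+5\eta)\varepsilon\le1$. Its size is at most $(2+4\eta)(1+8\eta)n/\varepsilon^2$.

Every cut of one component extends to a cut of the chain containing no other edges. Thus the sparsifier restricts to a sparsifier of each component. Undo the rescaling, give the weight of each merged edge to one of its constituents, and give loops weight zero. We obtain weights $w'$, of the same total size, that form an $\varepsilon_1$-cut sparsifier of every $\Gamma_k$.

*Step 3: return to $G$.* Fix $S\subseteq V$. Let $S_k$ be the set of blocks of $\Gamma_k$ whose first vertex lies in $S$. Call a block *split* if it has vertices on both sides of the cut. The segment of a split block contains an edge of $\partial S$. So the number $n_k$ of split blocks is at most $2|\partial S\cap E_{<k}|$.

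The sets $\partial S\cap E_k$ and $\partial S_k$ differ only in edges incident to split blocks. The edges at one block have total $w$-weight at most $B\bar w_k$. Their total $w'$-weight is at most $2B\bar w_k$, by the sparsifier property for the cut around that block. Therefore

$$|(w'-w)(\partial S\cap E_k)|\le\varepsilon_1w(\partial S_k)+3Bn_k\bar w_k\le\varepsilon_1w(\partial S\cap E_k)+4Bn_k\bar w_k .$$

By Lemma 5.4,

$$\sum_kn_k\bar w_k\le2\sum_{e\in\partial S}w_e\sum_{j\ge1}R^{-j}\le\frac4R\,w(\partial S).$$

Summing over $k$, the relative error is at most $\varepsilon_1+16B/R$. For small $\varepsilon$ this is at most $\varepsilon_1+\eta\varepsilon$.

Taking account of the initial use of Lemma 5.1, the original graph has a cut sparsifier with error $\bar\varepsilon=(\kappa+8\eta)\varepsilon$ and size at most

$$\{(2+4\eta)(1+8\eta)+\eta\}\,(\kappa+8\eta)^2\,\frac n{\bar\varepsilon^{\,2}} .$$

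As $\eta\to0$, the coefficient tends to $2\kappa^2=4/\pi$. Choose $\eta$ in terms of $\delta$, and then $\varepsilon_0$ in terms of $\eta$. ∎
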